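\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\intr}{int}

\title{Online Frank-Wolfe without polytope conditioning:\\ the optimal regret with one linear optimization per round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a polytope, Frank-Wolfe methods can match the rates of projected gradient methods, at the price of a condition number of the polytope. In online convex optimization with one linear optimization per round, the known regret bounds of order $\sqrt T$ for general polytopes are multiplied by such a condition number or by a power of the dimension $m$. The classical bound that avoids both factors has order $T^{3/4}$.

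We show that neither factor is needed. We give a deterministic algorithm that makes at most one linear optimization per round and has regret $(1+\delta)\sqrt T+\tilde O(m^{3/2})$ over every compact convex subset of the unit ball, for any fixed $\delta>0$. The leading term is that of projected online gradient descent. We also give a lower bound on a product of a cube and a simplex. Together these results determine the minimax regret, up to logarithmic factors, for all $m$ and $T$: it is $\min\{T^{3/4},\sqrt T+m^{3/2}\}$. Our bounds count oracle calls, not arithmetic operations.
\end{abstract}

\section{Introduction}

The Frank-Wolfe algorithm~\cite{FW56,Jag13} accesses its domain $C\subseteq\R^m$ through a \emph{linear optimization oracle}, which takes $p\in\R^m$ and returns a maximizer of $\ip{p}{\cdot}$ over $C$. We call the returned points \emph{atoms}. A basic question is how much is lost by using this oracle in place of projections.

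When $C=\conv(A)$ is a polytope, the usual answer is that one loses a condition number of the polytope. Variants of the algorithm converge linearly on smooth strongly convex objectives~\cite{BS17,GH16,LJ15}, at rates that involve geometric parameters of $C$. Pe\~na and Rodr\'iguez~\cite{PR19} unified these parameters through the \emph{facial distance} $\Phi(A)$, the least distance between a proper face and the convex hull of the remaining atoms. See~\cite{DMPW26,PW26} for recent work on this quantity. The ratio $\diam(A)/\Phi(A)$ is unbounded even in the plane, and it can be exponentially large for random polytopes~\cite{RS22}. For a single objective it can be avoided, as far as oracle calls are concerned, by running a cutting-plane method on the dual problem~\cite{GLS88}.

The online problem, which motivated the conditioning analysis of Garber and Hazan~\cite{GH16}, has no such remedy. In round $t=1,\dots,T$ a learner makes at most one oracle call and plays a point $u_t\in C$. It then receives a subgradient $g_t$ at $u_t$ of a convex loss $f_t$. Its \emph{regret} is
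\[
\sum_{t=1}^T f_t(u_t)-\min_{u\in C}\sum_{t=1}^T f_t(u).
\]
We normalize so that the learner starts from the known point $0\in C$, the set $C$ lies in the unit ball, and $\|g_t\|\le1$. For radius $D$ and Lipschitz constant $G$, all regret bounds are multiplied by $GD$. With projections, online gradient descent has regret $\sqrt T$~\cite{Zin03}, and the constant one is optimal~\cite{ABRT08}.

With one oracle call per round, the online Frank-Wolfe algorithm of Hazan and Kale~\cite{HK12,Haz16} has regret $O(T^{3/4})$. Whether order $\sqrt T$ is attainable has been a central question in projection-free learning since then. Garber and Hazan~\cite{GH16} attained it on polytopes, with an extra factor of $\sqrt m$ times a condition number of vertex-facet type. On a general domain one can hold each point for $\tilde O(m)$ rounds while a cutting-plane method computes the next projection. This gives regret $\tilde O(\sqrt{mT})$, the best bound known to us for large $T$. Other improvements need smooth losses~\cite{HM20}, curved domains~\cite{Mha22}, or a separation oracle~\cite{GK22,Mha24}. Weibel, Gaillard, Koolen, and Taylor~\cite{WGKT25} gave numerical evidence that a natural class of online Frank-Wolfe methods cannot improve the exponent $3/4$ in high dimension.

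This paper determines the optimal regret. Our main result (Theorem~\ref{thm.upper}) is a deterministic algorithm with regret
\[
(1+\delta)\sqrt T+\tilde O(m^{3/2})
\]
on every compact convex domain, for any fixed $\delta>0$, even against adaptively chosen losses. No condition number appears, not even inside a logarithm, and the dimension enters only additively. The algorithm makes $\tilde O(m^2\sqrt T)$ calls in total, so for large $T$ most rounds use no call. A matching lower bound (Theorem~\ref{thm.lower}) shows that the minimax regret is, up to logarithmic factors,
\[
T^{3/4}\ \text{ for } T\le m^2,\qquad m^{3/2}\ \text{ for } m^2\le T\le m^3,\qquad \sqrt T\ \text{ for } T\ge m^3 .
\]
Thus the algorithm of Hazan and Kale is essentially optimal until $T\approx m^2$, and the optimal regret then stays essentially flat until it meets that of gradient descent. We make no priority claim for the exponent $3/4$ in very high dimension. What we need from the lower bound is its dependence on $m$.

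These results concern oracle complexity. Like the center-of-gravity method, our algorithm evaluates integrals over convex bodies that it knows explicitly. We do not analyze the cost of doing so, and we do not propose the algorithm as a practical method. We have also not tried to optimize the logarithmic factors.

The algorithm keeps an inner and an outer approximation of the domain. The outer one determines where the learner would like to play, and the inner one certifies that this point is feasible. Section~\ref{sec.track} treats the inner approximation. Theorem~\ref{thm.track} shows that one call per round suffices to certify, without delay, all but $\tilde O(m)$ points of a slowly moving path, unless a halfspace is found that improves the outer approximation. The number of exceptions does not grow with the length of the path, apart from logarithms.

Section~\ref{sec.outer} introduces a potential attached to the outer approximation. Section~\ref{sec.alg} presents the algorithm. It works in phases, and each completed phase lowers the potential by enough to pay for its exceptional rounds. Section~\ref{sec.lower} proves the lower bound, and Section~\ref{sec.examples} gives two examples.

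Several ingredients have precedents. The outer potential is that of continuous exponential weights, and is related to the entropic barrier~\cite{BE19}. Cutting a polar body near its centroid combines ideas from~\cite{BV04,GLS88}. Garber and Kretzu~\cite{GK22} pay for oracle calls with the progress made by separating hyperplanes. Dyadic decomposition with work done in the background is a standard device in dynamic data structures~\cite{BS80,OvL81}. The lower bound uses the sparsity argument for the simplex from~\cite{Jag13}.

We write $\|\cdot\|$ for the Euclidean norm, $B$ for its unit ball, $h_K$ for the support function of $K$, and $K^\circ$ for its polar. The constants in $O(\cdot)$ are absolute, and $\tilde O(\cdot)$ also hides powers of $\log(mT)$.

\section{Following a path with one oracle call per round}\label{sec.track}

We use three standard facts. In the first two, $\xi$ is a real log-concave random variable. Recall that linear images of log-concave distributions are log-concave.
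\begin{description}
\item[(F1)] (Borell's lemma~\cite{Bor74}.) If $\Pr(|\xi|\le s)\ge 2/3$, which holds for $s=2(\E\xi^2)^{1/2}$, then $\E|\xi|^j\le (O(js))^j$ for all $j\ge1$. Hence $\E e^{|\xi|}=1+O(s)$ when $s$ is below an absolute constant. If $\xi$ has mean zero and small standard deviation $r$, then $\ln\E e^{\xi}\le r^2/2+O(r^3)$.
\item[(F2)] (Gr\"unbaum's inequality and a density bound~\cite{BV04,LV07}.) If $\xi$ has standard deviation $r>0$, then $\Pr(\xi>\E\xi+r/10)\ge 1/e-1/10>1/4$.
\item[(F3)] (\cite{KLS95}.) A convex body in $\R^m$ whose uniform distribution has mean $\bar p$ and covariance $S$ lies in $\bar p+(m+1)S^{1/2}B$.
\end{description}

In this section $K\subseteq\R^m$ is a convex body given by a linear optimization oracle. An \emph{inner body} is an explicitly known convex body $P\subseteq K$. A \emph{shallow cut} is a halfspace $\{y:\ip py\le\|p\|/10\}$, with $p\neq0$, that contains $K$. For $y\in\intr P$ define
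\[
\Lambda(P,y):=\ln\vol\big((P-y)^\circ\big)-\inf_{z\in\intr K}\ln\vol\big((K-z)^\circ\big).
\]
This quantity is nonnegative, and affine changes of coordinates leave it unchanged.

Let $\bar p$ and $S$ be the mean and covariance of the uniform distribution on $(P-y)^\circ$. We say that $y$ is \emph{safe} for $P$ if
\[
\bar p+\tfrac1{10}S^{1/2}B\subseteq 20B .
\]

\begin{proposition}\label{prop.safe}
There is an absolute constant $c_1>0$ such that the following holds with $\omega:=c_1/m$.
\begin{description}
\item[(a)] If $y$ is safe for $P$ and $\|e\|\le\omega$, then $y+e\in\intr P$ and $\Lambda(P,y+e)\le\Lambda(P,y)+1$.
\item[(b)] If $y\in\intr P$ is not safe and $\|y\|\le1/20$, then one oracle call gives either a shallow cut or a point $a\in K$ with $\Lambda(\conv(P\cup\{a\}),y)\le\Lambda(P,y)-1/4$.
\end{description}
\end{proposition}

\begin{proof}
Put $\Pi:=(P-y)^\circ$.

(a) Safety gives $\|\bar p\|\le20$ and $\|S^{1/2}\|\le200$. By (F3), $\Pi\subseteq420mB$. For $c_1\le1/840$ we thus have $|\ip pe|\le1/2$ on $\Pi$, and so $y+e\in\intr P$. The map $p\mapsto p/(1-\ip pe)$ takes $\Pi$ onto $(P-y-e)^\circ$ and has Jacobian $(1-\ip pe)^{-(m+1)}$. Hence, for $p$ uniform on $\Pi$,
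\[
\Lambda(P,y+e)-\Lambda(P,y)=\ln\E(1-\ip pe)^{-(m+1)}\le\ln\E\exp\big(2(m+1)|\ip pe|\big).
\]
The variable $2(m+1)\ip pe$ is log-concave, and its $L^2$ norm is at most $880c_1$. By (F1) the right side is at most one when $c_1$ is small.

(b) Choose $p\in\bar p+\frac1{10}S^{1/2}B$ with $\|p\|>20$, and let $a$ be the oracle's answer to $p$. If $\ip p{a-y}<1$, then $h_K(p)<1+\ip py\le\|p\|/10$, and we have a shallow cut.

Otherwise, adding $a$ to $P$ removes from $\Pi$ every $p'$ with $\ip{p'}{a-y}>\ip p{a-y}$. By the choice of $p$, this threshold exceeds the mean of $\ip{\cdot}{a-y}$ over $\Pi$ by at most a tenth of a standard deviation. By (F2), at least a quarter of the volume is removed, and $\ln(4/3)>1/4$.
\end{proof}

Proposition~\ref{prop.safe} defines a procedure that we call a \emph{walk}. It is given points $w_0,\dots,w_n\in\frac1{20}B$, with $w_0\in\intr P$ and $\|w_i-w_{i-1}\|\le\omega$. At each point it applies (b), enlarging the inner body, until that point is safe. It then moves to the next point. It stops if it finds a shallow cut. Every point visited lies in the current inner body. If at some moment the walk is at $w$ with inner body $P'$, then the number of calls so far, not counting one that finds a cut, is at most
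\begin{equation}\label{eq.walk}
4\big(n+\Lambda(P,w_0)-\Lambda(P',w)\big).
\end{equation}

A walk follows a path with few calls on average. However, the calls may come in long bursts, and the bursts may recur throughout the path. The next theorem removes the recurring bursts. It writes the current point as an average of dilated increments, one for each time scale. Each increment is known in advance and is reached by a closed walk from the origin. Closed walks can only lower $\Lambda(\cdot,0)$, and this bounds the total unplanned work.

\begin{theorem}\label{thm.track}
Assume $L\ge2$ is an integer, $T\le2^{L-1}$, and $0<\zeta\le\omega/(128L^2)$. Assume at most $T$ points $y_0=0,y_1,y_2,\dots$ are revealed, with $y_s$ revealed at the start of round $s$, and
\[
\|y_s-y_{s-1}\|\le2\zeta,\qquad\|y_s\|\le\frac1{80L}.
\]
Assume an initial procedure makes $n_0$ calls and produces an inner body $P$ for which $0$ is safe and $\Lambda(P,0)\le\Lambda_0$.

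Then there is a deterministic procedure that starts with the initial one in round $0$, makes at most one call per round, stops if it finds a shallow cut, and declares each round \emph{on time} or \emph{late}. It has the following properties.
\begin{description}
\item[(a)] If round $s$ is on time, then $y_s$ lies in the convex hull of $P$ and the answers received so far.
\item[(b)] At most $2n_0+8L\Lambda_0+3$ rounds are late.
\item[(c)] The first $s$ rounds use at most $n_0+4L\Lambda_0+1+64L^2\zeta s/\omega$ calls.
\end{description}
\end{theorem}

\begin{proof}
Let $j_0$ be the largest integer with $4L\zeta2^{j_0}\le\omega$. Then
\begin{equation}\label{eq.j0}
2^{j_0}>\frac{\omega}{8L\zeta}\ge16L .
\end{equation}
For $j\ge j_0$, divide time into \emph{$j$-blocks} of $2^j$ consecutive rounds. Let
\[
s_j:=\max\{0,\;2^j(\lfloor s/2^j\rfloor-1)\}
\]
be the start of the $j$-block preceding the one that contains $s$, or zero if there is none. Since $s_j=0$ for $j\ge L-1$,
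\[
y_s=(y_s-y_{s_{j_0}})+\sum_{j=j_0}^{L-2}(y_{s_j}-y_{s_{j+1}}).
\]
There are at most $L$ terms, and $0\in P$. So $y_s$ is certified once $L$ times each term is known to lie in an inner body.

Because $s-s_{j_0}\le2^{j_0+1}$, we have $L\|y_s-y_{s_{j_0}}\|\le\omega$. By Proposition~\ref{prop.safe}(a), $L$ times the first term always lies in $P$.

Next put $d_j:=L(y_{s_j}-y_{s_{j+1}})$. Because $0\le s_j-s_{j+1}\le2^{j+1}$,
\[
\|d_j\|\le\min\{\omega2^{j-j_0},\,1/40\}.
\]
As a function of $s$, the vector $d_j$ is constant on each $j$-block and vanishes on the first two. Its value on a block is known at the start of the preceding block.

\medskip
\noindent\emph{A program with no limit on calls.}
For each $j\in\{j_0,\dots,L-2\}$ there is a thread with its own inner body $P_j$, initially $P$. During each $j$-block, thread $j$ walks from $0$ to the value of $d_j$ on the next block and back to $0$. This takes at most $2\cdot2^{j-j_0}$ moves.

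The program proceeds in steps $s=0,1,\dots$. Thread $j$ may make one \emph{scheduled} call in each step $s\equiv2j\pmod{2L}$. So there is no scheduled call in odd steps, and at most one in even steps. If a thread has not finished its walk when its next block begins, it finishes at the start of that step with \emph{extra} calls. The $n_0$ initial calls are extra calls of step $0$. When step $s$ is complete, each $d_j$ lies in $P_j$, and so $y_s$ is certified.

By~\eqref{eq.j0}, thread $j$ has at least $\lfloor2^j/(2L)\rfloor\ge8\cdot2^{j-j_0}$ scheduled calls available per block. By~\eqref{eq.walk}, a completed walk makes at most $8\cdot2^{j-j_0}$ calls plus four times the decrease of $\Lambda(P_j,0)$ during the walk. For an unfinished walk the same bound holds with the decrease replaced by the initial value. These decreases telescope. Hence the program requests at most
\[
X:=n_0+4L\Lambda_0+1
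\]
extra calls. The last unit covers a call that finds a cut or is still pending.

In the first $s$ steps, thread $j$ starts at most $s/2^j$ nontrivial walks. So the total number of calls is at most $X+8Ls/2^{j_0}$, and (c) follows from~\eqref{eq.j0}.

\medskip
\noindent\emph{One call per round.}
In round $s$, run the program until it completes step $s$, finds a cut, or needs a second call. Declare the round on time in the first case only. This gives (a).

Consider a maximal run of $\ell$ consecutive late rounds. A call is made in each of them. Unless the run ends with a cut, one more call is pending at its end, and that call is not made in any other run. All these calls belong to the $\ell$ steps with the same indices as the rounds of the run, so at most $\lceil\ell/2\rceil$ of them are scheduled. Therefore the run accounts for at least $\ell/2$ extra calls, or at least $(\ell-1)/2$ if it ends with a cut. At most $2X+1$ rounds are late, which is (b).
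\end{proof}

\section{The outer potential}\label{sec.outer}

We return to a compact convex set $C$ with $0\in C\subseteq B$. Fix $\delta\in(0,1]$ and put
\[
L:=\lceil\log_2(4mT/\delta)\rceil,\qquad\beta:=\frac{mL}\delta,\qquad\epsilon:=\frac\delta{2T},\qquad K:=C+\epsilon B .
\]
One call to the oracle for $C$ answers a query $p\ne0$ for $K$: add $\epsilon p/\|p\|$ to the atom. For $p=0$ we use the answer $0$. All our inner bodies will be convex hulls of $\epsilon B$ and such answers. So their points lie within distance $\epsilon$ of the convex hull of $0$ and the atoms returned so far.

An \emph{outer body} is an explicitly known convex body $Q$ with $K\subseteq Q\subseteq2B$. For $\theta\in\R^m$ define
\[
\Psi_Q(\theta):=\frac1\beta\ln\left[\Big(\frac\beta{2\pi}\Big)^{m/2}\int_Q e^{\beta\ip\theta v-\beta\|v\|^2/2}\,dv\right].
\]
Let $\mu_{Q,\theta}$ be the probability measure on $Q$ with density proportional to the integrand. Let $x$ and $\Sigma$ be its mean and covariance. Then $\nabla\Psi_Q(\theta)=x$ and $\nabla^2\Psi_Q(\theta)=\beta\Sigma\preceq I$, where the inequality is that of Brascamp and Lieb~\cite{BL76}. Thus $\Psi_Q$ is convex with $1$-Lipschitz gradient, and its conjugate $\Psi_Q^*$ is $1$-strongly convex.

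The \emph{normalized coordinates} at $(Q,\theta)$ are $y=\Sigma^{-1/2}(v-x)$. Safety and shallow cuts will always refer to these coordinates. We also write $\|p\|_\Sigma:=\|\Sigma^{1/2}p\|$.

Our potential is
\[
W_Q(\theta):=\max_{v\in K}J_Q(\theta,v),\qquad\text{where}\quad J_Q(\theta,v):=\ip\theta v-\Psi_Q^*(v).
\]
It is convex with $1$-Lipschitz gradient, and $\nabla W_Q(\theta)$ is the maximizer. We have $W_Q\le\Psi_Q$. If $x\in K$, then $W_Q(\theta)=\Psi_Q(\theta)$ and $\nabla W_Q(\theta)=x$.

\begin{proposition}\label{prop.outer}
There are absolute constants $c_2\geq1$ and $r_0>0$, with $c_2r_0\le1/2$, such that the following holds for all outer bodies $Q'\subseteq Q$ and all $\theta$.
\begin{description}
\item[(a)] $W_Q(0)\le0$. For $u\in C$ we have $\Psi_Q^*(u)\le\frac12+\delta$, and hence $W_Q(\theta)\ge\ip\theta u-\frac12-\delta$.
\item[(b)] The point $z':=\nabla W_{Q'}(\theta)$ satisfies
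\[
\|z'-\nabla W_Q(\theta)\|^2\le2\big(W_Q(\theta)-W_{Q'}(\theta)\big),\qquad
\|z'-\nabla\Psi_Q(\theta)\|^2\le2\big(\Psi_Q(\theta)-W_{Q'}(\theta)\big).
\]
\item[(c)] Let $x,\Sigma$ belong to $(Q,\theta)$, and assume $r:=\beta\|\theta'-\theta\|_\Sigma\le r_0$. Then
\[
\Psi_Q(\theta')\le\Psi_Q(\theta)+\ip x{\theta'-\theta}+\frac{(1+c_2r)r^2}{2\beta},\qquad\|\nabla\Psi_Q(\theta')-x\|\le\frac1{\sqrt\beta}.
\]
If $Q'$ is the intersection of $Q$ with a shallow cut, then
\[
\Psi_{Q'}(\theta')\le\Psi_Q(\theta)+\ip x{\theta'-\theta}-\frac1{8\beta}.
\]
\end{description}
\end{proposition}

\begin{proof}
(a) The Gaussian normalization gives $\Psi_Q(0)\le0$. For $u\in C$, restrict the integral to $u+\epsilon B\subseteq Q$ and apply Jensen's inequality. Since $\vol(\epsilon B)\ge(2\epsilon/\sqrt m)^m$ and $\beta\ge m$,
\[
\Psi_Q(\theta)\ge\ip\theta u-\frac{1+\epsilon^2}2-\frac m\beta\ln\frac{4T}\delta\ge\ip\theta u-\frac12-\delta
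\]
for every $\theta$. This is the bound on $\Psi_Q^*(u)$.

(b) We have $\Psi_{Q'}\le\Psi_Q$, so $J_Q(\theta,z')\ge J_{Q'}(\theta,z')=W_{Q'}(\theta)$. The function $J_Q(\theta,\cdot)$ is $1$-strongly concave. Its maximum over $K$ is $W_Q(\theta)$, attained at $\nabla W_Q(\theta)$. Its maximum over $\R^m$ is $\Psi_Q(\theta)$, attained at $\nabla\Psi_Q(\theta)$. Both inequalities follow.

(c) Let $v$ have law $\mu_{Q,\theta}$, and put $\xi:=\beta\ip{\theta'-\theta}{v-x}$. This variable is log-concave, with mean zero and standard deviation $r$. For every outer body $Q'\subseteq Q$,
\[
\Psi_{Q'}(\theta')-\Psi_Q(\theta)-\ip x{\theta'-\theta}=\frac1\beta\ln\E\big[e^\xi\,\mathbf 1_{v\in Q'}\big].
\]
Taking $Q'=Q$ and using (F1) gives the first inequality. Since $\Psi_Q$ is convex with $1$-Lipschitz gradient, $\|\nabla\Psi_Q(\theta')-x\|^2$ is at most twice the left side, and hence at most $2r^2/\beta\le1/\beta$.

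For a shallow cut, (F2) gives $\Pr(v\in Q')\le3/4$. So the expectation is at most $3/4+\E(e^{|\xi|}-1)$. By (F1) this is at most $7/8$ when $r_0$ is small.
\end{proof}

The learner cannot evaluate $W_Q$, because $K$ is unknown. The next proposition shows that $O(mL)$ calls suffice to approximate its gradient. The same calls either lower the potential or prepare the ground for Theorem~\ref{thm.track}.

\begin{proposition}\label{prop.setup}
There is an absolute constant $\alpha\in(0,1/16]$ with the following property. Given an outer body $Q$ and $\theta$ with $\|\theta\|\le T$, a deterministic procedure makes $O(mL)$ calls and returns a point $\bar v$ of an inner body with $\|\bar v-\nabla W_Q(\theta)\|\le1/\sqrt\beta$. It also returns one of the following:
\begin{description}
\item[(i)] an outer body $Q'\subseteq Q$ with $W_{Q'}(\theta)\le W_Q(\theta)-\alpha/\beta$; or
\item[(ii)] an inner body $P$ for which the mean $x$ of $\mu_{Q,\theta}$ is safe, with $\Lambda(P,x)=O(mL)$.
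\end{description}
\end{proposition}

\begin{proof}
Write $J:=J_Q(\theta,\cdot)$. For a convex body $P$ with $\epsilon B\subseteq P\subseteq K$, put
\[
D_P(p):=\Psi_Q(\theta-p)+h_P(p).
\]
Fenchel duality gives $\min D_P=\max_{v\in P}J(v)$. The function $D_P$ is $4$-Lipschitz. By Proposition~\ref{prop.outer}(a), $D_P(p)\ge\epsilon\|p\|-2$, while $D_P(0)\le2T$. So its minimizers lie in the ball of radius $(2T+2)/\epsilon$.

Run the center-of-gravity method on $D_K$ over this ball. Each iteration needs one oracle call. After $n$ iterations, the best query point is optimal up to $(1-1/e)^{n/m}$ times the oscillation of the objective~\cite[Theorem~2.1]{Bub15}. Let $\hat p$ be the best query point, and let $P$ be the convex hull of $\epsilon B$ and the answers.

The values and subgradients used are also valid for $D_P$, so the run is equally a run on $D_P$. Thus $n=O(mL)$ iterations give
\[
D_K(\hat p)\le J(v^*)+\frac{\alpha}{2\beta},
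\]
where $v^*$ maximizes $J$ over $P$.

Put $\bar v:=(1-\lambda)v^*$, where $\lambda:=\alpha/(2\beta(2T+2))$. Then $\bar v+\lambda\epsilon B\subseteq P$. Since $J$ is concave, $J(0)\ge-2$, and $J(v^*)\le2T$, we get
\begin{equation}\label{eq.gap}
J(\bar v)\ge D_K(\hat p)-\frac\alpha\beta\ge W_Q(\theta)-\frac\alpha\beta .
\end{equation}
Strong concavity gives the required bound on $\|\bar v-\nabla W_Q(\theta)\|$.

Let $Q':=\{v\in Q:\ip{\hat p}v\le h_K(\hat p)\}$. If $\Psi_{Q'}(\theta)\le J(\bar v)-\alpha/\beta$, return $Q'$. Then (i) holds, because $W_{Q'}\le\Psi_{Q'}$ and $J(\bar v)\le W_Q(\theta)$.

Assume this test fails. Let $v$ have law $\mu_{Q,\theta-\hat p}$, and put $\xi:=\beta(\ip{\hat p}v-h_K(\hat p))$. By~\eqref{eq.gap},
\[
\E\big[e^\xi\,\mathbf 1_{\xi\le0}\big]=e^{\beta(\Psi_{Q'}(\theta)-D_K(\hat p))}\ge1-2\alpha .
\]
Hence $\Pr(|\xi|>\sqrt\alpha)\le2\alpha/(1-e^{-\sqrt\alpha})$, which is at most $1/3$ for small $\alpha$. By (F1),
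\[
\beta\big(\Psi_Q(\theta)-D_K(\hat p)\big)=\ln\E e^\xi\le O(\sqrt\alpha).
\]
Together with~\eqref{eq.gap}, and for small $\alpha$, this gives
\begin{equation}\label{eq.close}
\beta\big(\Psi_Q(\theta)-J(\bar v)\big)=O(\sqrt\alpha)\le\frac1{16}.
\end{equation}

Let $\bar y:=\Sigma^{-1/2}(\bar v-x)$ and $r:=\alpha^{1/4}\le r_0$. Choose $p$ with $\beta\|p\|_\Sigma=r$ and $\beta\ip p{\bar v-x}=r\|\bar y\|$. We have $\Psi_Q^*(\bar v)\ge\ip{\theta+p}{\bar v}-\Psi_Q(\theta+p)$, so Proposition~\ref{prop.outer}(c) yields
\[
\beta\big(\Psi_Q(\theta)-J(\bar v)\big)\ge r\|\bar y\|-r^2 .
\]
Therefore $\|\bar y\|=O(\alpha^{1/4})\le1/20$ for small $\alpha$.

Now walk from $\bar y$ to $0$ in normalized coordinates, using $O(m)$ moves. In the original coordinates, $(P-\bar v)^\circ\subseteq(\lambda\epsilon)^{-1}B$, and $(K-z)^\circ\supseteq\frac14B$ for $z\in K$. So $\Lambda(P,\bar v)=O(mL)$, and by~\eqref{eq.walk} the walk makes $O(mL)$ calls.

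If the walk is completed, we obtain (ii). If it finds a shallow cut, let $Q'$ be the intersection of $Q$ with that cut. By Proposition~\ref{prop.outer}(c) and~\eqref{eq.close},
\[
W_{Q'}(\theta)\le\Psi_Q(\theta)-\frac1{8\beta}\le J(\bar v)-\frac1{16\beta}\le W_Q(\theta)-\frac\alpha\beta,
\]
and we obtain (i).
\end{proof}

\section{An online algorithm with optimal regret}\label{sec.alg}

Algorithm~\ref{alg} maintains $\theta_t=-\eta\sum_{s<t}g_s$. Within a phase it follows a linear model of $\nabla\Psi_Q(\theta_t)$ whose slope is too large by the factor $\kappa:=1+\delta$. This overshoot costs a factor $\kappa$ in the usual second-order term of the regret. In return, it lowers the potential even in a phase that finds no cut.

The parameters are as follows. Let $\rho:=c_3\delta/L$ and $\gamma:=\delta\rho^2/4$. The absolute constant $c_3>0$ is small enough that
\[
2\rho\le\min\Big\{r_0,\ \frac1{80L},\ \frac\delta{2c_2}\Big\},\qquad\gamma\le\alpha .
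\]
Let $n_0,\Lambda_0=O(mL)$ be the bounds provided by Proposition~\ref{prop.setup}, and put
\[
N:=\max\Big\{2n_0+8L\Lambda_0+3,\ \frac{L^2}\omega\Big\}=O(mL^2),\qquad
\eta:=\min\Big\{\frac1{\sqrt T},\ \frac\gamma{32N\sqrt\beta}\Big\},\qquad\zeta:=\eta\sqrt\beta .
\]
Thus $\zeta N\le\gamma/32$ and $\zeta\le\omega/(128L^2)$.

\begin{algorithm}[ht]
\caption{Online Frank-Wolfe with inner and outer bodies}\label{alg}
\begin{algorithmic}[1]
\State Put $Q:=2B$, $b:=0$, $\theta_1:=0$.
\For{each phase, with first round $t_0$}
\State Let $x,\Sigma$ be the mean and covariance of $\mu_{Q,\theta_{t_0}}$.
\State \parbox[t]{0.88\linewidth}{Using one call per round, run the procedure of Proposition~\ref{prop.setup} on $(Q,\theta_{t_0})$. In case (ii), continue as in Theorem~\ref{thm.track} along the path $y_s:=\kappa\beta\Sigma^{1/2}(\theta_{t_0+s}-\theta_{t_0})$ in normalized coordinates. All rounds that are not on time in the sense of that theorem are late.\strut}
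\For{each round $t$ of the phase}
\State Put $v_t:=x+\Sigma^{1/2}y_{t-t_0}$ if the round is on time, and $v_t:=b$ if it is late.
\State Play the point $u_t$ nearest to $v_t$ in the convex hull of $0$ and the atoms so far.
\State Receive $g_t$ and put $\theta_{t+1}:=\theta_t-\eta g_t$.
\State \parbox[t]{0.83\linewidth}{End the phase if case (i) or a shallow cut occurred in this round, if $\beta\|\theta_{t+1}-\theta_{t_0}\|_\Sigma\ge\rho$, or if $t=T$.\strut}
\EndFor
\State \parbox[t]{0.88\linewidth}{Replace $Q$ by $Q'$ in case (i), or by its intersection with the shallow cut if one was found. Put $b:=\bar v$.\strut}
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm.upper}
Assume $C\subseteq\R^m$ is compact and convex with $0\in C\subseteq B$. Assume the losses are convex and $\|g_t\|\le1$ for all $t$. Let $\delta\in(0,1]$ and $L=\lceil\log_2(4mT/\delta)\rceil$. Then Algorithm~\ref{alg} plays points of $C$, makes at most one oracle call per round, and satisfies
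\[
\sum_{t=1}^Tf_t(u_t)-\min_{u\in C}\sum_{t=1}^Tf_t(u)\le(1+3\delta)\sqrt T+O\big(\delta^{-7/2}m^{3/2}L^{9/2}\big).
\]
The total number of oracle calls is $O(\delta^{-4}m^2L^5\sqrt T)$.
\end{theorem}

\begin{proof}
We first check that the algorithm is well defined. Since $\beta\Sigma\preceq I$, the vector $\beta\Sigma^{1/2}(\theta_t-\theta_{t_0})$ moves by at most $\zeta$ per round. Its norm is less than $\rho$ in every round of the phase, and at most $2\rho$ when the phase ends. So the path $(y_s)$ satisfies the assumptions of Theorem~\ref{thm.track}. Because $N\zeta<\rho$, only the horizon can end a phase before the procedure of Proposition~\ref{prop.setup} is complete. Each phase has at most $N$ late rounds. Finally, each $v_t$ lies in the convex hull of inner bodies, so $\|u_t-v_t\|\le\epsilon$.

Let phase $k$ consist of the rounds $t_k\le t<t_{k+1}$. Let $Q_k$ and $b_k$ be the values of $Q$ and $b$ during this phase. Put
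\[
E_k:=W_{Q_k}(\theta_{t_k}),\quad z_k:=\nabla W_{Q_k}(\theta_{t_k}),\quad e_k:=\|b_k-z_k\|,\quad
\Gamma_k:=\sum_{t=t_k}^{t_{k+1}-1}\ip{\theta_{t+1}-\theta_t}{v_t}.
\]
Then $E_1\le0$, and $e_1=0$ by symmetry. We claim that for each phase there is $\Delta_k\ge0$ with
\begin{equation}\label{eq.phase}
E_{k+1}\le E_k+\Gamma_k+\frac{\kappa\eta^2}2(t_{k+1}-t_k)-\Delta_k+\eta N\Big(e_k+\frac1{\sqrt\beta}+\sqrt{2\Delta_k}\Big),
\end{equation}
and that for each phase except the last,
\begin{equation}\label{eq.carry}
\Delta_k\ge\frac\gamma\beta,\qquad e_{k+1}\le\frac2{\sqrt\beta}+\sqrt{2\Delta_k}.
\end{equation}
To prove the claim, write $\theta:=\theta_{t_k}$, $\theta':=\theta_{t_{k+1}}$, $Q:=Q_k$, and $Q':=Q_{k+1}$. There are two cases.

\medskip
\noindent\textbf{Case 1:} the phase does not reach outcome (ii) of Proposition~\ref{prop.setup}.

All its rounds are late. Hence $\Gamma_k=\ip{\theta'-\theta}{b_k}$ and $\|\theta'-\theta\|\le\eta N\le1/\sqrt\beta$. Put
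\[
\Delta_k:=W_Q(\theta)-W_{Q'}(\theta),\qquad z':=\nabla W_{Q'}(\theta).
\]
Proposition~\ref{prop.outer}(b) gives $\|z'-z_k\|\le\sqrt{2\Delta_k}$. Since $\nabla W_{Q'}$ is $1$-Lipschitz,
\[
E_{k+1}\le E_k-\Delta_k+\ip{\theta'-\theta}{z'}+\tfrac12\|\theta'-\theta\|^2,
\]
and~\eqref{eq.phase} follows. If the phase is not the last, it ends with outcome (i). Then $\Delta_k\ge\alpha/\beta\ge\gamma/\beta$, and
\[
e_{k+1}\le\|\bar v-z_k\|+\|z_k-z'\|+\|z'-z_{k+1}\|\le\frac1{\sqrt\beta}+\sqrt{2\Delta_k}+\frac1{\sqrt\beta}.
\]

\medskip
\noindent\textbf{Case 2:} the phase reaches outcome (ii).

Now $x\in K$, so $z_k=x$ and $E_k=\Psi_Q(\theta)$. Define
\[
U(\vartheta):=\Psi_Q(\theta)+\ip x{\vartheta-\theta}+\frac{\kappa\beta}2\|\vartheta-\theta\|_\Sigma^2,\qquad\Delta_k:=U(\theta')-E_{k+1}.
\]
In an on-time round, $v_t=\nabla U(\theta_t)$. In a late round,
\[
\|v_t-\nabla U(\theta_t)\|\le e_k+\frac{2\rho}{\sqrt\beta}\le e_k+\frac1{\sqrt\beta}.
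\]
Moreover $\nabla^2U\preceq\kappa I$. Summing the second-order expansions of $U$ over the phase gives
\[
U(\theta')\le E_k+\Gamma_k+\frac{\kappa\eta^2}2(t_{k+1}-t_k)+\eta N\Big(e_k+\frac1{\sqrt\beta}\Big).
\]
Put $r:=\beta\|\theta'-\theta\|_\Sigma\le2\rho$. By Proposition~\ref{prop.outer}(c),
\[
\Delta_k\ge U(\theta')-\Psi_Q(\theta')\ge\frac{(\delta-c_2r)r^2}{2\beta}\ge\frac{\delta r^2}{4\beta}\ge0 .
\]
This proves~\eqref{eq.phase}.

If the phase ends because $r\ge\rho$, the last display gives $\Delta_k\ge\gamma/\beta$. If it ends with a shallow cut, the last inequality of Proposition~\ref{prop.outer}(c) gives $\Delta_k\ge1/(8\beta)\ge\gamma/\beta$. Finally, $\Psi_Q(\theta')-E_{k+1}\le\Delta_k$. So parts (b) and (c) of that proposition yield
\[
e_{k+1}\le\|\bar v-x\|+\|x-\nabla\Psi_Q(\theta')\|+\|\nabla\Psi_Q(\theta')-z_{k+1}\|\le\frac2{\sqrt\beta}+\sqrt{2\Delta_k}.
\]
The claim is proved.

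\medskip
Suppose there are $n$ phases. Sum~\eqref{eq.phase} and use~\eqref{eq.carry} to bound each $e_k$. With $\Gamma:=\sum_k\Gamma_k$, we get
\[
E_{n+1}\le\Gamma+\frac{\kappa\eta^2T}2+\sum_{k=1}^n\left(-\Delta_k+\frac{3\zeta N}\beta+2\zeta N\sqrt{\frac{2\Delta_k}\beta}\right).
\]
Recall that $\zeta N\le\gamma/32$ and $\gamma\le1$. If $\Delta_k\ge\gamma/\beta$, each of the two positive terms in the $k$-th summand is at most $\Delta_k/4$. For any $\Delta_n\ge0$, the last summand is at most $(3\zeta N+2\zeta^2N^2)/\beta\le\delta$. Therefore
\begin{equation}\label{eq.total}
E_{n+1}\le\Gamma+\frac{\kappa\eta^2T}2+\delta-\frac{(n-1)\gamma}{2\beta}.
\end{equation}
For $u\in C$, Proposition~\ref{prop.outer}(a) gives $E_{n+1}\ge\ip{\theta_{T+1}}u-\frac12-\delta$. Since
\[
\ip{\theta_{T+1}}u-\Gamma=\eta\sum_t\ip{g_t}{v_t-u},
\]
convexity of the losses gives
\[
\sum_{t=1}^T\big(f_t(u_t)-f_t(u)\big)\le\sum_{t=1}^T\ip{g_t}{v_t-u}+\epsilon T\le\frac{1/2+2\delta}\eta+\frac{(1+\delta)\eta T}2+1 .
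\]
The regret bound follows, because $\eta T\le\sqrt T$ and
\[
\frac1\eta\le\sqrt T+\frac{32N\sqrt\beta}\gamma=\sqrt T+O\big(\delta^{-7/2}m^{3/2}L^{9/2}\big).
\]

It remains to count calls. We have $\Gamma\le2\eta T$ and $E_{n+1}\ge-2$, so~\eqref{eq.total} gives $n=O(\beta\sqrt T/\gamma)$. By Theorem~\ref{thm.track}(c), the number of calls is $O(nN+mL^2\zeta T)=O(\delta^{-4}m^2L^5\sqrt T)$.
\end{proof}

\section{A matching lower bound}\label{sec.lower}

Let $\mathcal R(m,T)$ be the least worst-case expected regret of a learner, possibly randomized, that makes at most one oracle call per round and almost surely plays feasible points. The worst case is over all domains, oracles, and loss sequences normalized as in the introduction.

\begin{theorem}\label{thm.lower}
There are absolute constants $c,c'>0$ such that for all $m,T\ge1$
\[
c\left(\sqrt T+\frac{\min\{T^{3/4},m^{3/2}\}}{\ln(2m)}\right)\le\mathcal R(m,T)\le c'\min\left\{T^{3/4},\ \sqrt T+m^{3/2}\ln^{9/2}(2mT)\right\}.
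\]
The lower bound holds already for polytopes and for losses fixed in advance, even if the learner sees all of $f_t$ after round $t$.
\end{theorem}

\begin{proof}
The upper bound is the better of Theorem~\ref{thm.upper} with $\delta=1$ and the $O(T^{3/4})$ guarantee of online Frank-Wolfe~\cite{HK12,Haz16}. Linear losses with random signs on a segment give the classical lower bound of order $\sqrt T$.

For the other term, put $k:=\lfloor\min\{m/2,\sqrt T\}\rfloor$. It suffices to prove a lower bound of order $k^{3/2}/\ln k$ when $k$ exceeds an absolute constant. Consider
\[
C:=\Big[-\tfrac1{\sqrt k},\tfrac1{\sqrt k}\Big]^k\times\Delta_{k-1}\subseteq\R^{2k},
\]
where $\Delta_{k-1}$ is the standard simplex. The learner starts at a vertex, and the oracle returns vertices by a fixed rule. The diameter of $C$ is $\sqrt6$, so translating and scaling $C$ into our normalization affects only constants.

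The learner almost surely plays in the convex hull of the starting vertex and the atoms returned so far. To see this, let $S$ be a set of vertices that contains the starting one. Give $\conv(S)$ an oracle that agrees with ours whenever our answer lies in $S$. The runs on $C$ and on $\conv(S)$ coincide as long as all answers lie in $S$, and the learner must be feasible on $\conv(S)$. There are finitely many choices of $S$, so the assertion follows.

Put $\ell:=\lceil32\ln k\rceil$ and $\tau:=\lfloor k/(16\ell)\rfloor$. Divide the first $k\tau\le T$ rounds into $k$ stages of $\tau$ rounds each. Let $\sigma_1,\dots,\sigma_k$ be independent uniform signs, and let $\bar w$ be the barycenter of the simplex. In stage $i$ the loss is
\[
f(z,w):=\max\left\{\|w-\bar w\|,\ \max_{j\le i}\Big(\frac1{\sqrt k}-\sigma_jz_j\Big)\right\},
\]
and after stage $k$ it is zero. These losses are convex, nonnegative, and $1$-Lipschitz. All of them vanish at $(\sigma/\sqrt k,\bar w)\in C$.

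In stage $i\ge\ell$, call an atom \emph{old} if it is the starting vertex or was returned by the end of stage $i-\ell$. An old atom is independent of $\sigma_{i-\ell+1},\dots,\sigma_i$. By Hoeffding's inequality, the probability that its corresponding cube coordinates agree in sign with at least $3\ell/4$ of these signs is at most $e^{-\ell/8}\le k^{-4}$. There are at most $k^2+1$ atoms and $k$ stages. So with probability at least $1/2$, in every stage $i\ge\ell$ every old atom disagrees with at least $\ell/4$ of these signs. Assume this event holds.

Suppose that in some stage $i\ge\ell$ the learner plays a point $(z,w)$ with loss at most $1/(4\sqrt k)$. Write this point as a convex combination of the available atoms. For $j\le i$, the quantity $1/\sqrt k-\sigma_jz_j$ equals $2/\sqrt k$ times the weight of the atoms that disagree with $\sigma_j$. That weight is therefore at most $1/8$. Averaging over the last $\ell$ indices shows that the old atoms have total weight at most $1/2$.

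There are at most $\ell\tau\le k/16$ other atoms. So some set $I$ of at most $k/16$ simplex coordinates satisfies $\sum_{j\in I}w_j\ge1/2$. On the other hand,
\[
\sum_{j\in I}w_j\le\frac{|I|}k+\sqrt{|I|}\,\|w-\bar w\|\le\frac1{16}+\frac1{16},
\]
a contradiction.

Hence the expected regret is at least $(k-\ell)\tau/(8\sqrt k)$, which has order $k^{3/2}/\ln k$. Some fixed choice of the signs attains at least this value.
\end{proof}

\section{Some examples}\label{sec.examples}

The first example contrasts Theorem~\ref{thm.upper} with bounds based on conditioning. The second explains why Theorem~\ref{thm.track} certifies points as they are needed, rather than certifying a whole neighborhood once per phase.

\begin{example}\rm
Let $m\ge2$ and $\tau\in(0,1]$. Let $A$ be the vertex set of the box $[0,1/\sqrt m]^{m-1}\times[0,\tau/\sqrt m]$. Two opposite facets are at distance $\tau/\sqrt m$. So~\cite[Theorem~1]{PR19} gives $\Phi(A)\le\tau/\sqrt m$, while $\diam(A)\ge1/\sqrt2$.

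A regret bound proportional to $\diam(A)/\Phi(A)$, or to its vertex-facet analogue, grows without limit as $\tau\downarrow0$. The bound of Theorem~\ref{thm.upper} is the same for every $\tau$, including $\tau=0$. It is also unchanged if the box is rotated in a way unknown to the learner, or if arbitrary atoms from the unit ball are added.
\end{example}

\begin{example}\rm
Let $K=B$ in the setting of Section~\ref{sec.track}. There is no shallow cut. For any $n\ge2$ answers $a_1,\dots,a_n$ and a uniformly random unit vector $p$,
\[
\E\max_i\ip p{a_i}\le\sqrt{\frac{2\ln n}m}.
\]
So the convex hull of the answers contains no ball about the origin with a larger radius. This is the phenomenon behind~\cite{BF87}.

Thus polynomially many calls cannot produce a convex hull that contains a ball of radius $1/(80L)$ when $m$ is large relative to $L$. Theorem~\ref{thm.track} nevertheless certifies almost every point of any sufficiently slow path in that ball, in the round in which the point is revealed.
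\end{example}

\end{document}
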